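\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\theenumi{\roman{enumi}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\Real}{Re}

\title{Ramanujan coverings for arbitrary irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

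\begin{document}

\begin{abstract}
Hall, Puder and Sawin asked for which representations $\pi$ of a finite group $\Gamma$ every graph has a $\Gamma$-labeling whose twisted adjacency matrix obeys the Ramanujan bound. Their method of interlacing polynomials requires $\pi(\Gamma)$ to be a complex reflection group. We prove that in large degree irreducibility is enough. If $\pi$ is any nontrivial irreducible representation of dimension $k$ and $\Delta\geq\Delta_0(k)$, then every loopless multigraph of maximum degree at most $\Delta$ has a labeling with all eigenvalues below $2\sqrt{\Delta-1}$. In particular, connected bipartite regular graphs of large degree have Ramanujan coverings with any prescribed $2$-transitive monodromy group. We also show that $\Delta_0$ must depend on $k$, and that for irregular graphs the bound cannot be replaced by the spectral radius of the universal cover.
\end{abstract}

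\maketitle

\section{Introduction}
A theorem of Heilmann and Lieb \cite{HL} places the roots of the matching polynomial of a graph of maximum degree $\Delta\ge2$ in the interval $[-2\sqrt{\Delta-1},2\sqrt{\Delta-1}]$. Marcus, Spielman and Srivastava \cite{MSS} used it to show that every such graph has a signing with largest eigenvalue at most $2\sqrt{\Delta-1}$. Through the $2$-lifts of Bilu and Linial \cite{BL} this yields bipartite Ramanujan graphs of all degrees. Hall, Puder and Sawin \cite{HPS} replaced the signs by matrices from a representation $\pi$ of a finite group $\Gamma$, and asked which pairs $(\Gamma,\pi)$ guarantee the Ramanujan bound \cite[Question 1.6]{HPS}. They proved the one-sided bound when the exterior powers of $\pi$ are irreducible and distinct and $\pi(\Gamma)$ is generated by pseudo-reflections. The first condition identifies the expected characteristic polynomial with an average of matching polynomials, which Amini \cite{Ami} showed to have a stable multivariate refinement. The second provides an interlacing family. Cyclic coverings of degree $3$ and $4$ were treated in \cite{LPV,CV}, also by interlacing. These conditions are very restrictive. For instance, no representation of a non-abelian simple group satisfies them.

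In this paper we remove both conditions for graphs of large degree. We prove in Theorem \ref{thm:main} that if $\pi$ is any nontrivial irreducible representation of dimension $k$ of a finite or compact group, and $\Delta\geq \Delta_0(k)$, then every loopless multigraph of maximum degree at most $\Delta$ has a $\Gamma$-labeling $\gamma$ with
\[
\lambda_{\max}(A_{\gamma,\pi})<2\sqrt{\Delta-1}.
\]
There is no error term and no assumption on the size, girth or expansion of the graph. For irreducible representations and regular graphs, this answers the one-sided question of Hall, Puder and Sawin in all but finitely many degrees. It also gives Ramanujan coverings of bipartite graphs with any prescribed $2$-transitive monodromy group (Corollary \ref{cor:twotrans}). In the final section we show that the question has a negative answer for some irreducible representations if either small degrees or irregular graphs are admitted.

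The proof does not use real-rootedness. We weight each labeling by a power of a determinant, set the weight to zero when the spectral bound fails, and add the vertices one at a time. Determinant weights and vertex insertion were used for signings by Jadbabaie, Saberi and Sra \cite{JSS}, and subsequently in \cite{Bei,XuAlg}. The induction over subgraphs goes back to \cite{HL}. For signings each step is linear, whereas for matrix labels the Schur complement is a matrix whose fluctuations cause a loss. No loss can be afforded, since the recursion is critical at $2\sqrt{\Delta-1}$. Our main contribution is an inequality (Proposition \ref{prop:key}) showing that a high power of the determinant always compensates for these fluctuations.

\section{Preliminaries}
\subsection{Group labelings and Ramanujan coverings}
We follow the terminology of \cite{HPS}. All graphs are finite and loopless, and multiple edges are allowed. Every edge has two orientations $e$ and $-e$. Let $\Gamma$ be a compact group, for example a finite one, and let $\pi:\Gamma\to \mathrm{U}(k)$ be a continuous unitary representation. A \emph{$\Gamma$-labeling} of a graph $G$ assigns an element $\gamma(e)\in\Gamma$ to each oriented edge, subject to $\gamma(-e)=\gamma(e)^{-1}$. In a \emph{random labeling} the labels of different edges are independent and Haar distributed. The \emph{$(\Gamma,\pi)$-covering} $A_{\gamma,\pi}$ is the Hermitian block matrix with $k\times k$ blocks
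\[
(A_{\gamma,\pi})_{uv}=\sum_{e:u\to v}\pi(\gamma(e)),\qquad u,v\in V(G).
\]
For connected $G$ let $\rho(G)$ be the spectral radius of the universal covering tree, so that $\rho(G)=2\sqrt{\Delta-1}$ if $G$ is $\Delta$-regular with $\Delta\geq2$. The covering is \emph{one-sided Ramanujan} if $\lambda_{\max}(A_{\gamma,\pi})\leq\rho(G)$, and \emph{Ramanujan} if $\|A_{\gamma,\pi}\|\le\rho(G)$. If $G$ is bipartite, then the spectrum of $A_{\gamma,\pi}$ is symmetric about zero and the two notions agree.

The \emph{holonomy} of a closed walk is the product of the labels along it. The holonomies of the closed walks at a fixed vertex form the \emph{monodromy group} of $\gamma$. An $S_d$-labeling determines a $d$-sheeted covering graph of $G$. Its eigenvalues are those of $G$ together with those of $A_{\gamma,\std}$, where $\std$ is the action of $S_d$ on the vectors in $\mathbb{C}^d$ with zero sum. Such a \emph{$d$-covering} is called Ramanujan if $A_{\gamma,\std}$ is.

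\subsection{Moments of an irreducible representation}
For complex $k\times k$ matrices write
\[
\tau(B)=\frac1k\tr B,\qquad \ip{B}{B'}=\Real\tau(B^*B'),\qquad |B|^2=\ip BB.
\]
The operator norm satisfies $|B|\le\|B\|\le\sqrt k\,|B|$. Let $\cA$ be the \emph{real} linear span of $\pi(\Gamma)$. It is a real $*$-algebra containing $I$, and a Euclidean space of dimension $N\le 2k^2$.

\begin{lemma}\label{lem:moments}
Let $\pi$ be nontrivial and irreducible, and let $U=\pi(g)$ with $g$ Haar distributed. Then
\begin{enumerate}
\item $\E\, U=0$,
\item $\E\, UBU^*=\tau(B)I$ for every $k\times k$ matrix $B$,
\item $\E\ip UB^2=|B|^2/N$ for every $B\in\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements are Schur's lemma. The covariance operator $S(B)=\E\ip UB U$ on $\cA$ commutes with left and right multiplication by $\pi(\Gamma)$, and hence by $\cA$. Thus $S(B)=BS(I)=S(I)B$, and Schur's lemma gives $S(I)=zI$ with $z\in\mathbb{C}$. Since $S$ is self-adjoint,
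\[
|z|^2=\ip{S(I)}{S(I)}=\ip{I}{S^2(I)}=\Real z^2,
\]
so $z$ is real. Finally $zN=\tr S=\E|U|^2=1$.
\end{proof}
\noindent
Consequently, if $\xi$ is a standard Gaussian vector in $\cA$, then $N^{-1/2}\xi$ and $U$ have the same first and second moments as random vectors in $\cA$.

\subsection{Two probabilistic inequalities}
We shall need the following standard results.

\begin{theorem}[Brascamp--Lieb \cite{BrL}]\label{thm:bl}
Let $\Omega$ be an open convex subset of a Euclidean space, and let $\psi\in C^2(\Omega)$ satisfy $\nabla^2\psi\succeq H$ for a fixed positive definite operator $H$. If $\mu$ is the probability measure on $\Omega$ with density proportional to $e^{-\psi}$, then every polynomial $f$ satisfies
\[
\Var_\mu f\le \E_\mu\ip{\nabla f}{H^{-1}\nabla f}.
\]
\end{theorem}

\begin{theorem}[Burkholder \cite{Bur}]\label{thm:burk}
There is an absolute constant $C$ such that every finite real martingale difference sequence $(d_i)$ satisfies $\|\sum_i d_i\|_{L^4}^2\le C\sum_i\|d_i\|_{L^4}^2$.
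\end{theorem}

\section{Ramanujan coverings for irreducible representations}
Recall that a \emph{pseudo-reflection} is a matrix $B$ of finite order such that $B-I$ has rank one. The following is \cite[Theorem 1.11]{HPS}.

\begin{theorem}[Hall--Puder--Sawin \cite{HPS}]\label{thm:hps}
Let $\pi$ be a $k$-dimensional representation of a finite group $\Gamma$. Suppose that the exterior powers $\bigwedge^j\pi$, $0\le j\le k$, are irreducible and pairwise non-isomorphic, and that $\pi(\Gamma)$ is generated by pseudo-reflections. Then every connected graph has a one-sided Ramanujan $(\Gamma,\pi)$-covering.
\end{theorem}

\begin{remark}
If $\pi(\Gamma)$ contains a nontrivial scalar matrix, one may use scalar labels only and apply Theorem \ref{thm:hps} in dimension one. A non-abelian simple group has no nontrivial scalars in any irreducible representation. It has no pseudo-reflections either, because these have determinant different from $1$.
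\end{remark}
\noindent
We now state our main result.

\begin{theorem}\label{thm:main}
For every $k\geq1$ there are constants $\Delta_0(k)$ and $c(k)>0$ with the following property. Let $\pi$ be a nontrivial irreducible $k$-dimensional representation of a compact group $\Gamma$, and let $G$ be a graph on $n$ vertices with maximum degree at most $\Delta$, where $\Delta\ge\Delta_0(k)$. Then a random $\Gamma$-labeling $\gamma$ satisfies
\[
\mathbb{P}\left(\lambda_{\max}(A_{\gamma,\pi})<2\sqrt{\Delta-1}\right)\ \geq\ c(k)^n.
\]
In particular, every connected $\Delta$-regular graph has a one-sided Ramanujan $(\Gamma,\pi)$-covering, which is Ramanujan if the graph is bipartite.
\end{theorem}

Until the end of Section \ref{sec:key} the representation $\pi$ is as in Theorem \ref{thm:main}. The theorem rests on an inequality that describes the addition of one vertex. For a Hermitian matrix $Y$ of any size and an integer $r\geq1$, put
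\[
w_r(Y)=\begin{cases}\det(Y)^r&\text{if }Y\succ0,\\ 0&\text{otherwise.}\end{cases}
\]
Any product containing a factor $w_r(Y)=0$ is understood to be zero. Let $M=(M_{ab})_{a,b=1}^q$ be a positive semidefinite block matrix with blocks in $\cA$. For $\mathbf{u}=(u_1,\dots,u_q)\in\cA^q$ define
\begin{equation}\label{eq:XY}
X(\mathbf u)=\frac1q\sum_{a,b=1}^q u_aM_{ab}u_b^*\succeq0,\qquad Y(\mathbf u)=2I-X(\mathbf u).
\end{equation}
We attach three parameters to $M$,
\begin{equation}\label{eq:params}
m=\frac1q\sum_a\tau(M_{aa}),\qquad s=\frac1q\sum_a|M_{aa}|^2,\qquad \sigma^2=\frac1{q^2}\sum_{a\ne b}|M_{ab}|^2,
\end{equation}
and note that $m^2\le s$. Let $\mathbf U=(U_1,\dots,U_q)$ consist of independent copies of $U$.

\begin{proposition}\label{prop:key}
There are positive integers $p,q_0$ and a constant $c_0>0$, depending only on $k$, such that for all $q\ge q_0$ and all $M$ as above, the matrix $Y=Y(\mathbf U)$ satisfies
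\begin{enumerate}
\item $\E\left[w_p(Y)\left(\tau(Y^{-2})-1\right)\right]\le s-1$,
\item $\E\, w_p(Y)\ge c_0$ whenever $s\le 3/2$.
\end{enumerate}
\end{proposition}
\noindent
Equality holds in (i) when $M$ is the identity matrix, which is the situation on the infinite regular tree. We prove the proposition in Sections \ref{sec:gauss} and \ref{sec:key}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $q=\Delta-1\geq\max(q_0,9)$, write $w=w_p$, and put
\[
Q=2I-q^{-1/2}A_{\gamma,\pi}.
\]
We must bound the probability that $Q\succ0$. For $S\subseteq V(G)$ let $Q_S$ be the principal submatrix of $Q$ with blocks indexed by $S$, and let $Z(S)=\E\, w(Q_S)$, with $Z(\emptyset)=1$. We prove by induction on $|S|$ that
\begin{itemize}
\item[(a)] $Z(S)\ge (c_0/6)^{|S|}$,
\item[(b)] $\E\left[w(Q_S)\,|(Q_S^{-1})_{vv}|^2\right]\le Z(S)$ for every $v\in S$ that has at most $q$ edges into $S$.
\end{itemize}
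Both are trivial for $S=\emptyset$. Let $v\in S$ and $S'=S\setminus\{v\}$. Let $e_1,\dots,e_\ell$ be the edges from $v$ to $S'$, with endpoints $v_1,\dots,v_\ell$, which need not be distinct. The matrices $U_a=\pi(\gamma(e_a))$ are independent of each other and of $Q_{S'}$. On the event $Q_{S'}\succ0$ set
\[
M_{ab}=(Q_{S'}^{-1})_{v_av_b},\qquad Y=2I-\frac1q\sum_{a,b=1}^\ell U_aM_{ab}U_b^*.
\]
The matrix $M$ is positive semidefinite. Its blocks lie in $\cA$, since $Q_{S'}^{-1}$ is a real polynomial in $Q_{S'}$. As $Y$ is the Schur complement of $Q_{S'}$ in $Q_S$,
\begin{equation}\label{eq:schur}
w(Q_S)=w(Q_{S'})\,w(Y),\qquad\text{and}\qquad (Q_S^{-1})_{vv}=Y^{-1}\ \text{ if }Q_S\succ0.
\end{equation}
Let $\nu$ be the probability measure with density $w(Q_{S'})/Z(S')$ with respect to the law of the labels inside $S'$. Each $v_a$ has an edge to $v\notin S'$, and hence at most $q$ edges into $S'$. The induction hypothesis (b) therefore gives
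\begin{equation}\label{eq:ih}
\E_\nu|M_{aa}|^2\le1\qquad(1\le a\le\ell).
\end{equation}

Suppose that $\ell\le q$, and pad $M$ with zero blocks to size $q$. By \eqref{eq:schur}, Proposition \ref{prop:key}(i) and \eqref{eq:ih},
\[
\E\left[w(Q_S)\left(|(Q_S^{-1})_{vv}|^2-1\right)\right]\le Z(S')\,\E_\nu(s-1)\le0.
\]
This proves (b).

In every case $\ell\le q+1$. Pad $M$ to size $q+1$ and multiply it by $(q+1)/q$, so that $Y$ has the form \eqref{eq:XY} with $q+1$ in place of $q$. The parameter $s$ of the new matrix satisfies $\E_\nu s\le(1+1/q)^2\le5/4$, whence $\nu(s\le3/2)\ge1/6$ by Markov's inequality. Now \eqref{eq:schur} and Proposition \ref{prop:key}(ii) give $Z(S)\ge (c_0/6)Z(S')$, which proves (a).

The diagonal entries of $Q$ equal $2$, so $w(Q)\le2^{pkn}$ by Hadamard's inequality. Hence
\[
\mathbb{P}(Q\succ0)\geq 2^{-pkn}Z(V(G))\geq(2^{-pk}c_0/6)^n.\qedhere
\]
\end{proof}

The probability in Theorem \ref{thm:main} does not decay with the number of edges. This allows us to prescribe the monodromy group exactly.

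\begin{corollary}\label{cor:mono}
Let $\pi$ be a nontrivial irreducible representation of a finite group $\Gamma$. If $\Delta$ is large enough in terms of $|\Gamma|$, then every connected $\Delta$-regular graph has a one-sided Ramanujan $(\Gamma,\pi)$-covering with monodromy group $\Gamma$.
\end{corollary}
\begin{proof}
Fix a spanning tree. The holonomies of the $n\Delta/2-n+1$ fundamental cycles of a random labeling are independent and uniform in $\Gamma$. There are at most $2^{|\Gamma|}$ proper subgroups, each of index at least $2$. So the monodromy group is proper with probability at most $2^{|\Gamma|-n(\Delta/2-1)}$. For large $\Delta$ this is less than $c(k)^n$ for all $n\geq1$ and all $k\le|\Gamma|$.
\end{proof}

\begin{corollary}\label{cor:twotrans}
For every $d\geq2$ there is a constant $\Delta_1(d)$ such that, for every $2$-transitive group $\Gamma\le S_d$ and every $\Delta\ge\Delta_1(d)$, every connected bipartite $\Delta$-regular graph has a Ramanujan $d$-covering with monodromy group $\Gamma$.
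\end{corollary}
\begin{proof}
The restriction of $\std$ to a $2$-transitive group is nontrivial and irreducible, so Corollary \ref{cor:mono} applies.
\end{proof}

\begin{example}
Corollary \ref{cor:twotrans} applies to the alternating groups $A_d$ with $d\geq4$, to the Mathieu groups, and to the affine and projective groups over finite fields. Starting from $K_{\Delta,\Delta}$, it produces infinite towers of simple bipartite Ramanujan graphs in which the monodromy group of each step is chosen freely among the $2$-transitive groups on a bounded number of points.
\end{example}

\section{Determinant-weighted Gaussian quadratic forms}\label{sec:gauss}
In this section we prove a Gaussian version of Proposition \ref{prop:key}, with a strict gain in part (i). Fix any $q\geq1$ and $M$ as in \eqref{eq:XY}. Give $\cA^q$ the inner product $\sum_a\ip{u_a}{u'_a}$ and let $\xi$ be a standard Gaussian vector in $\cA^q$. Put $\mathbf W=N^{-1/2}\xi$. Throughout this section $X=X(\mathbf W)$ and $Y=2I-X$.

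Regard elements of $\cA^q$ as block row vectors, and define a linear operator $L$ on $\cA^q$ by $L\eta=(Nq)^{-1}\eta M$. It is self-adjoint. For Hermitian $B\in\cA$, the map $\eta\mapsto B\eta$ is self-adjoint, commutes with $L$ and has norm at most $\|B\|$. Moreover
\begin{equation}\label{eq:quad}
\tau(BX)=\ip{\xi}{BL\xi}.
\end{equation}
Taking $B=I$ shows that $L$ is positive semidefinite. Denote its eigenvalues by $\lambda_j$. By Lemma \ref{lem:moments},
\[
\sum_j\lambda_j=\E\,\tau(X)=m,\qquad \sum_j\lambda_j^2=\E\ip{L\xi}{L\xi}=\frac1{Nq^2}\sum_{a,b}|M_{ab}|^2\ge\frac{\sigma^2}N.
\]
For an integer $r\ge1$ let $z_r=\E\, w_r(Y)>0$. Let $\mu_r$ be the law of $\xi$ reweighted by $w_r(Y)/z_r$, and write $\E_r$ for expectation under $\mu_r$. Define
\[
\kappa_r=\sum_j\frac{rk\lambda_j^2}{1+rk\lambda_j},\qquad\bar\kappa_r=\min(\kappa_r,1).
\]
Since $\lambda_j\le m$, we have
\begin{equation}\label{eq:kappa}
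\kappa_r\ge\frac{\sigma^2}{N(1+m)}.
\end{equation}
The next lemma shows that the weight raises the mean of $Y$ by at least $\kappa_r$, while the variance of $Y$ is smaller than this by a factor of order $r$.

\begin{lemma}\label{lem:tilt}
We have $\E_rY=y_rI$ for a number $y_r\in(0,2]$, and
\[
y_r\ge2-m+\kappa_r,\qquad \E_r|Y-y_rI|^2\le\frac{8k^2\bar\kappa_r}{r}.
\]
\end{lemma}
\begin{proof}
The measure $\mu_r$ has density proportional to $e^{-\psi}$ on the open convex set $\{X\prec2I\}$, where $\psi=\frac12\ip\xi\xi-r\log\det Y$. Along a line $\xi+t\eta$ we have $X''\succeq0$ and $\tau(X'')=2\ip\eta{L\eta}$. Since $Y^{-1}\succeq\frac12I$,
\[
-(\log\det Y)''=\tr(Y^{-1}X'')+\tr(Y^{-1}X'Y^{-1}X')\ge k\ip\eta{L\eta}.
\]
Thus Theorem \ref{thm:bl} applies with $H=I+rkL$.

The measure $\mu_r$ is invariant under $\xi\mapsto\pi(g)\xi$, so $\E_rY$ is scalar by Lemma \ref{lem:moments}(ii). It is also even, so Theorem \ref{thm:bl} for linear functions gives $\E_r\ip\xi\eta^2\le\ip\eta{H^{-1}\eta}$ for all $\eta$. Therefore
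\[
2-y_r=\E_r\ip\xi{L\xi}\le\sum_j\frac{\lambda_j}{1+rk\lambda_j}=m-\kappa_r.
\]

Let $B\in\cA$ be Hermitian with $|B|=1$. The gradient of \eqref{eq:quad} is $2BL\xi$ and $\|B\|^2\le k$, so
\[
\Var_{\mu_r}\tau(BX)\le4k\,\E_r\ip\xi{L^2H^{-1}\xi}.
\]
The last expectation is at most $\sum_j\lambda_j^2(1+rk\lambda_j)^{-2}\le\kappa_r/(rk)$. It is also at most $2/(rk)$, because $L^2H^{-1}\preceq L/(rk)$ and $\tau(X)<2$ on the support of $\mu_r$. Hence the variance is at most $8\bar\kappa_r/r$. Now sum over an orthonormal basis of the Hermitian part of $\cA$, which has at most $k^2$ elements.
\end{proof}

Let $\Phi$ be a real polynomial function on the Hermitian $k\times k$ matrices. Taylor's theorem on the compact convex set $\{0\preceq Y\preceq2I\}$ and Lemma \ref{lem:tilt} give
\begin{equation}\label{eq:poly}
\left|\E_r\Phi(Y)-\Phi(y_rI)\right|\le C_\Phi\,\bar\kappa_r/r,
\end{equation}
where $C_\Phi$ depends only on $\Phi$ and $k$. To make use of this we express inverses through the adjugate $\adj Y=\det(Y)Y^{-1}$.

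\begin{lemma}\label{lem:zlower}
If $r$ is large enough in terms of $k$ and $m\le5/4$, then $z_r\ge(2-m)^{rk}$.
\end{lemma}
\begin{proof}
For $0\le t\le1$ let $Y_t=2I-tX$ and $z(t)=\E\, w_r(Y_t)$. For $r\geq2$ the function $w_r$ is continuously differentiable, with bounded derivative on $\{Y\preceq 2I\}$. Differentiating under the expectation and using $tX=2I-Y_t$, we obtain
\[
tz'(t)=-rk\,\E\left[w_{r-1}(Y_t)\left(2\tau(\adj Y_t)-\det Y_t\right)\right].
\]
Fix $t>0$, and let $\E_{r-1}$, $y=y_{r-1}$ and $\kappa=\kappa_{r-1}$ refer to the matrix $tM$. Then
\[
\frac{tz'(t)}{z(t)}=-rk\,(2\theta-1),\qquad\text{where}\quad \theta=\frac{\E_{r-1}\tau(\adj Y_t)}{\E_{r-1}\det Y_t}.
\]
By Lemma \ref{lem:tilt} we have $2\geq y\ge2-tm+\kappa\ge3/4$. Apply \eqref{eq:poly} to the numerator and denominator of $\theta$. For large $r$ and some $C=C(k)$ this gives
\[
\theta\le\frac1y+\frac{C\kappa}r\le\frac1{2-tm}-\frac\kappa4+\frac{C\kappa}r\le\frac1{2-tm}.
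\]
Hence $z'(t)/z(t)\ge-rkm/(2-tm)$. Integrating from $z(0)=2^{rk}$ proves the lemma.
\end{proof}

For $p=r+2$, the function in Proposition \ref{prop:key}(i) is
\begin{equation}\label{eq:F}
F(Y)=w_{r+2}(Y)\left(\tau(Y^{-2})-1\right)=w_r(Y)\Psi(Y),
\end{equation}
where $\Psi(Y)=\tau\left((\adj Y)^2\right)-\det(Y)^2$ is a polynomial that does not depend on $r$.

\begin{lemma}\label{lem:gauss}
If $r$ is large enough in terms of $k$, then
\[
\E\, F(Y)\le2(m-1)-(3/4)^{rk}\,\bar\kappa_r.
\]
\end{lemma}
\begin{proof}
Drop the subscript $r$ from $y_r,z_r,\kappa_r,\bar\kappa_r$. Put $\beta=(3/4)^{rk}$ and $\varepsilon=C_\Psi\bar\kappa/r$. We take $r$ so large that Lemma \ref{lem:zlower} holds, $\beta\le1/2$, and $r\ge C_\Psi(2+e^{kC_\Psi})$. By \eqref{eq:poly} and Lemma \ref{lem:tilt},
\begin{equation}\label{eq:two}
\E\, F(Y)\le z\left(y^{2k-2}(1-y^2)+\varepsilon\right),\qquad 1-y\le m-1-\kappa.
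\end{equation}
We also have $z\le y^{rk}$. Indeed, by Jensen's inequality and the concavity of $\log\det$,
\[
1\ge\mathbb{P}(Y\succ0)=z\,\E_r\det(Y)^{-r}\ge z\exp\left(-r\,\E_r\log\det Y\right)\ge zy^{-rk}.
\]

Suppose first that $y\le1+\varepsilon$. Then $z\le e^{kC_\Psi}$, and $z\le1$ if $y\le1$. Hence
\[
\E\, F(Y)\le2\max(1-y,0)+e^{kC_\Psi}\varepsilon\le2(1-y)+(2+e^{kC_\Psi})\varepsilon\le2(m-1)-\bar\kappa.
\]

Suppose next that $y>1+\varepsilon$. Then \eqref{eq:two} gives
\[
\E\, F(Y)\le z\left(2(1-y)+\varepsilon\right)\le z(1-y)<0.
\]
If $m\le1$, then $z\ge1$ by Lemma \ref{lem:zlower}, so $\E\, F(Y)\le2(1-y)+\varepsilon\le2(m-1)-\bar\kappa$. If $1<m\le5/4$, then $z\ge\beta$ by the same lemma, so
\[
\E\, F(Y)\le\beta(m-1-\kappa)\le2(m-1)-\beta\bar\kappa.
\]
If $m>5/4$, then the asserted upper bound is positive and there is nothing to prove.
\end{proof}

\section{The one-vertex inequality}\label{sec:key}
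We now prove Proposition \ref{prop:key}. When $\sigma$ is bounded away from zero, the gain in Lemma \ref{lem:gauss} absorbs the error made in replacing $\mathbf U$ by $\mathbf W$. When $\sigma$ is small we expand $F$ directly.

Fix $r=r(k)\ge4k$ such that Lemma \ref{lem:gauss} holds for $r$ and Lemma \ref{lem:zlower} holds for $p=r+2$. From now on $C$ denotes constants that depend only on $k$. Let $\cK$ be the convex set of Hermitian $k\times k$ matrices $Y\preceq2I$, which contains every $Y(\mathbf u)$. Since $r\ge4$, the functions $w_p$ and $F$ are of class $C^3$. They vanish, with their derivatives, outside the positive definite cone. Hence they and their first three derivatives are bounded on $\cK$. Put
\[
s_0=1+\sup_{\cK}F.
\]
The first lemma is an instance of Lindeberg's replacement method \cite{Lin}.

\begin{lemma}\label{lem:lindeberg}
If $\Phi$ is $w_p$ or $F$, then
\[
\left|\E\,\Phi(Y(\mathbf U))-\E\,\Phi(Y(\mathbf W))\right|\le Cs^{3/4}q^{-1/2}.
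\]
\end{lemma}
\begin{proof}
Write $X(\mathbf u)=RR^*$, where $R=q^{-1/2}\mathbf uM^{1/2}$. Fix all coordinates of $\mathbf u$ except $u_a$, and let $u_a=tB$ with $B\in\cA$. Then $R$ is affine in $t$, with $\|R'\|^2\le\|B\|^2\|M_{aa}\|/q$, and
\[
X'=R'R^*+R(R')^*,\qquad X''=2R'(R')^*,\qquad X'''=0.
\]
The derivatives of $\Phi$ vanish unless $\|R\|^2\le2$. Therefore
\[
\left|\frac{d^3}{dt^3}\Phi(Y(\mathbf u))\right|\le C\|R'\|^3\le C\|B\|^3\left(\|M_{aa}\|/q\right)^{3/2}.
\]
Expand to second order at $u_a=0$. The Taylor polynomial has the same expectation for $u_a=U_a$ as for $u_a=W_a$, since their first two moments agree. Replacing the coordinates one at a time thus changes the expectation by at most
\[
Cq^{-3/2}\sum_a\|M_{aa}\|^{3/2}\le Cs^{3/4}q^{-1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:small}
There are $\sigma_0>0$ and $q_1$, depending only on $k$, such that $\E\, F(Y(\mathbf U))\le s-1$ whenever $s\le s_0$, $\sigma\le\sigma_0$ and $q\ge q_1$.
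\end{lemma}
\begin{proof}
Let $M_{aa}^\circ=M_{aa}-\tau(M_{aa})I$ and $\delta=s-m^2$. Then
\[
\frac1q\sum_a|M_{aa}^\circ|^2\le\frac1q\sum_a|M_{aa}-mI|^2=\delta\le s_0.
\]
Decompose $X(\mathbf U)=mI+D+T$, where
\[
D=\frac1q\sum_aU_aM_{aa}^\circ U_a^*,\qquad T=\frac1q\sum_{a<b}\left(U_aM_{ab}U_b^*+U_bM_{ba}U_a^*\right).
\]
By Lemma \ref{lem:moments}(ii) the summands of $D$ are centered. They are also independent, so $\E|D|^2\le\delta/q$. Since $|D|\le\sqrt{s_0}$, we get $\E|D|^3\le C\delta/q$.

Each summand of $T$ is real-bilinear in two independent centered matrices. So the entries of different summands are uncorrelated with each other and with the entries of $D$. The normalized trace of the summand indexed by $a<b$ is $2q^{-1}\ip{U_b}{U_aM_{ab}}$. Using Lemma \ref{lem:moments}(iii), we find that
\begin{equation}\label{eq:T}
\E|T|^2\le2\sigma^2,\qquad \E\,\tau(T)^2=\frac{2\sigma^2}N\ge\frac{\sigma^2}{k^2}.
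\end{equation}
Apply Theorem \ref{thm:burk} to each real coordinate of $T$, first to the sum over $b$ and then, with $U_b$ given, to the sum over $a<b$. This gives $\E|T|^4\le C\sigma^4$, and hence $\E|T|^3\le C\sigma^3$.

Taylor's theorem at $Y_0=(2-m)I\in\cK$ now yields
\[
\E\, F(Y(\mathbf U))\le F(Y_0)+\tfrac12\E\, F''(Y_0)[T,T]+C\delta/q+C\sigma^3.
\]
For $y>0$ we have $F(yI)=y^{pk-2}(1+y)(1-y)\le2(1-y)$, and for $y\le0$ we have $F(yI)=0$. Thus $F(Y_0)\le2(m-1)$. Replacing $F''(Y_0)$ by $F''(I)$ costs at most
\[
C|m-1|\sigma^2\le(m-1)^2+C\sigma^4.
\]
Multiplying the expansions
\[
\det(I-T)^p=1-pk\,\tau(T)+\cdots,\qquad \tau\left((I-T)^{-2}\right)-1=2\tau(T)+3|T|^2+\cdots
\]
shows that $\frac12F''(I)[T,T]=3|T|^2-2pk\,\tau(T)^2$. By \eqref{eq:T} and $p\ge4k$, its expectation is at most $-2\sigma^2$. Altogether
\[
\E\, F(Y(\mathbf U))\le m^2-1+C\delta/q-2\sigma^2+C\sigma^3+C\sigma^4.
\]
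For $q$ large and $\sigma$ small this is at most $m^2-1+\delta=s-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
If $s>s_0$, then (i) holds by the choice of $s_0$. If $s\le s_0$ and $\sigma\le\sigma_0$, then it is Lemma \ref{lem:small}. In the remaining case $m\le\sqrt{s_0}$ and $\sigma>\sigma_0$. By \eqref{eq:kappa}, the number $\bar\kappa_r$ is then bounded below by a positive constant depending only on $k$. Lemmas \ref{lem:gauss} and \ref{lem:lindeberg} give, for $q$ large in terms of $k$,
\[
\E\, F(Y(\mathbf U))\le2(m-1)-(3/4)^{rk}\bar\kappa_r+Cq^{-1/2}\le2(m-1)\le m^2-1\le s-1.
\]
For (ii), note that $s\le3/2$ implies $m\le5/4$. Lemmas \ref{lem:zlower} and \ref{lem:lindeberg} give
\[
\E\, w_p(Y(\mathbf U))\ge(3/4)^{pk}-Cq^{-1/2}\ge\tfrac12(3/4)^{pk}
\]
for $q$ large in terms of $k$.
\end{proof}

\section{Graphs without Ramanujan coverings}
The bound in Theorem \ref{thm:main} cannot be made two-sided. Already for signings, Xu \cite{Xu} found a cubic graph with no Ramanujan $2$-covering, and Beiruty \cite{Bei} found regular examples in every degree $\Delta\geq3$. We show here that two other restrictions are needed as well.

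First, $\Delta_0$ cannot be independent of $k$. The argument is the amenability obstruction of Lubotzky and Weiss \cite{LW}. For a prime $\ell$, let $\mathrm{AGL}_1(\ell)$ be the $2$-transitive group of invertible affine maps of $\mathbb{F}_\ell$.

\begin{proposition}\label{prop:affine}
Let $\Delta\ge3$, and let $G$ consist of two vertices joined by $\Delta$ edges. For all large primes $\ell$, the graph $G$ has no one-sided Ramanujan $(\mathrm{AGL}_1(\ell),\std)$-covering.
\end{proposition}
\begin{proof}
Choose $\varepsilon>0$ with $\Delta(1-\varepsilon)>2\sqrt{\Delta-1}$. The free metabelian group on generators $a_1,\dots,a_\Delta$ is amenable, so it has a finite nonempty subset $K$ with $|a_iK\triangle K|\le\varepsilon|K|$ for all $i$. Since $\mathrm{AGL}_1(\ell)$ is metabelian, any labels $g_1,\dots,g_\Delta$ define an action of this group on $\mathbb{F}_\ell$. Let $f\ge0$ be the unit vector with
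\[
f(x)^2=|\{h\in K:h\cdot0=x\}|/|K|.
\]
Then $\|g_if-f\|_2^2\le\|g_if^2-f^2\|_1\le\varepsilon$. The support of $f$ has at most $|K|$ points, so the projection of $f$ onto the constants has squared norm at most $|K|/\ell$. If $\ell\ge2|K|/\varepsilon$, then the component $f_0$ of $f$ with zero sum satisfies $f_0^*g_if_0\ge1-\varepsilon$ for all $i$. Placing $f_0$ at both vertices gives $\lambda_{\max}(A_{\gamma,\std})\ge\Delta(1-\varepsilon)$.
\end{proof}

Second, $2\sqrt{\Delta-1}$ cannot in general be replaced by $\rho(G)$. As in \cite{Xu,Bei}, the examples consist of many short cycles attached to a tree.

\begin{proposition}\label{prop:irregular}
Let $\pi$ be any unitary representation of $\Gamma$ of dimension $k$.
\begin{enumerate}
\item If every $\pi(g)$ has the eigenvalue $1$, then some connected simple bipartite graph has no one-sided Ramanujan $(\Gamma,\pi)$-covering.
\item If every $\pi(g)$ has an eigenvalue in $\{1,-1\}$, then some connected simple graph has no Ramanujan $(\Gamma,\pi)$-covering.
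\end{enumerate}
\end{proposition}
\begin{proof}
Put $b=20k$ and $x=2b^2$. Let $\ell=4$ in case (i) and $\ell=3$ in case (ii). Take $b$ disjoint $\ell$-cycles and attach $x^2-2x-3$ leaves to each of their vertices. Form $G$ by joining a new vertex $o$ to one vertex $v_j$ of the $j$th cycle, for each $j$.

We claim that $\rho(G)\le x$. Root the universal cover at a vertex over $o$, and let $\theta=1-b/x$. For an edge from a parent $u$ to a child $v$, use the inequality $2|f(u)f(v)|\le a|f(u)|^2+a^{-1}|f(v)|^2$ with
\[
a=\begin{cases}1/x&\text{if $v$ is a leaf},\\ 2/x&\text{if $v$ lies over $o$},\\ x/(2b)&\text{if $u$ lies over $o$},\\ \theta&\text{if the edge lies over a cycle}.\end{cases}
\]
It suffices to check that the total coefficient of each $|f(u)|^2$ is at most $x$. It equals $x$ at a leaf, and is at most $x/2+x/2$ at a vertex over $o$. At a vertex over a cycle the leaves contribute $x-2-3/x$. The other edges contribute $2b/x+2\theta=2$ if the parent lies over $o$. Otherwise they contribute at most $\theta^{-1}+\theta+2/x\le2+3/x$. This proves the claim.

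Let $A=A_{\gamma,\pi}$, and let $J$ be the set of cycles whose holonomy has the eigenvalue $1$ under $\pi$. For $j\in J$ there are unit vectors $f_j(v)$ on the $j$th cycle with $f_j(u)=A_{uv}f_j(v)$ along all its edges. Put $f_j(u)=x^{-1}A_{uv}f_j(v)$ at each leaf $u$ attached to a vertex $v$ of this cycle, and $f_j=0$ elsewhere. Then
\[
f_j^*(xI-A)f_j=\ell\left(x-2-\frac{x^2-2x-3}x\right)=\frac{3\ell}x.
\]
The vectors $h_j=A_{ov_j}f_j(v_j)$ are unit vectors in $\mathbb{C}^k$. So there is a unit vector $\varphi\in\mathbb{C}^k$ with $\sum_{j\in J}|h_j^*\varphi|^2\ge|J|/k$. Let $f(o)=\varphi$, and let $f=\frac x{3\ell}\sum_{j\in J}(h_j^*\varphi)f_j$ away from $o$. Then
\[
f^*(xI-A)f=x-\frac x{3\ell}\sum_{j\in J}|h_j^*\varphi|^2\le x\left(1-\frac{|J|}{3\ell k}\right).
\]
Hence $\lambda_{\max}(A)>x\ge\rho(G)$ whenever $|J|>3\ell k$.

In case (i) we have $|J|=20k>12k$. In case (ii), replacing $A$ by $-A$ negates the holonomy of every triangle. The argument therefore applies to one of $A$ and $-A$ with $|J|\ge10k>9k$.
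\end{proof}

\begin{corollary}
For every even $d$ there is a connected simple graph with no Ramanujan $d$-covering.
\end{corollary}
\begin{proof}
A permutation with at least two cycles has the eigenvalue $1$ in $\std$. A $d$-cycle has the eigenvalue $-1$ when $d$ is even. Apply Proposition \ref{prop:irregular}(ii).
\end{proof}

\begin{example}
Hall, Puder and Sawin \cite{HPS} single out the action of $\mathrm{PSL}_2(\mathbb{F})$ on the projective line over a finite field $\mathbb{F}$ as a case of their question that Theorem \ref{thm:hps} does not reach. If $|\mathbb{F}|$ is odd, then every element has order less than $|\mathbb{F}|+1$, and so has at least two cycles. By Proposition \ref{prop:irregular}(i), some bipartite graph has no Ramanujan covering for this pair. By Corollary \ref{cor:twotrans}, every connected bipartite regular graph whose degree is large in terms of $|\mathbb{F}|$ does have one. The case of fixed degree and large $|\mathbb{F}|$ is not settled by our results.
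\end{example}

Two further problems remain. The constant $\Delta_0(k)$ given by our proof is very large, and we do not know its true order of growth. We also do not know whether Theorem \ref{thm:main} extends to reducible representations without invariant vectors. Our argument does not, since it relies on Lemma \ref{lem:moments}(ii) to average away the traceless parts of the blocks $M_{aa}$. Such an extension would give Ramanujan Galois coverings of bipartite regular graphs of large degree with an arbitrary finite group of deck transformations.

\end{document}
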